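\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,esint}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbf R}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\bx}{{\bf x}}
\newcommand{\bz}{{\bf z}}
\newcommand{\pd}{\partial}
\newcommand{\mF}{{\mathcal F}}
\newcommand{\mK}{{\mathcal K}}
\newcommand{\no}{{\scriptscriptstyle\perp}}
\newcommand{\ta}{{\scriptscriptstyle\parallel}}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Elliptic measure beyond transversal regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every real divergence form elliptic equation with bounded measurable coefficients, elliptic measure and surface measure are mutually absolutely continuous on almost every translate of any bounded chord-arc domain, and on almost every vertical translate of any Lipschitz graph domain. No symmetry, and no regularity in any direction, is assumed. The Poisson kernel is an $A_\infty$ weight as a function of the boundary point and the translation jointly. For $t$-independent coefficients this is the theorem of Hofmann, Kenig, Mayboroda and Pipher. On a fixed half space, the proof gives a criterion for $A_\infty$ which covers both $t$-independent and Dahlberg--Kenig--Pipher coefficients. We deduce, in all dimensions, that a Carleson condition on the $q$-th power of the transversal derivative of the coefficients implies $A_\infty$ when $q=1$, and we show that it does not when $q>1$.
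\end{abstract}

\maketitle

\section{Introduction}

We study the Dirichlet problem, with data in Lebesgue spaces, for the scalar equation
$$
  \divv A\nabla u=0
$$
on domains $\Omega\subset\R^{1+n}$, $n\ge1$. Points are written $\bx=(t,x)$, the vertical unit vector is $e=(1,0)$, and $\R^{1+n}_+=\{t>0\}$. The subscripts $\no$ and $\ta$ indicate vertical and horizontal parts. The coefficients are real, measurable and \emph{$\kappa$-elliptic} for some $0<\kappa\le1$, meaning that
$$
  A(\bx)\xi\cdot\xi\ge\kappa|\xi|^2,\qquad |A(\bx)|\le\kappa^{-1}.
$$
Neither symmetry nor $t$-independence is assumed. The transpose of $A$ is $A^*$.

A \emph{chord-arc domain} is an NTA domain, in the sense of \cite{JK2}, with $n$-Ahlfors regular boundary. We write $\sigma$ for surface measure, $\Delta=\Delta(\xi,r)=B(\xi,r)\cap\pd\Omega$ for surface balls, and $\bx_\Delta$ for a corkscrew point of $\Delta$. The solution with continuous data $f$ is $\int f\,d\omega^{\bx}$, where $\omega^\bx$ is the elliptic measure. The Dirichlet problem is solvable in $L_q(\sigma)$ for some $q<\infty$, with non-tangential maximal estimates, precisely when $\omega\in A_\infty(\sigma)$. This means that $\omega$ has a density which satisfies a reverse H\"older inequality on all surface balls.

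For the Laplacian, $\omega\in A_\infty(\sigma)$ is due to Dahlberg \cite{D} on Lipschitz domains, and to David and Jerison \cite{DJ} and Semmes \cite{S} on chord-arc domains. For general $A$, Caffarelli, Fabes and Kenig \cite{CFK} and Modica and Mortola \cite{MM} showed that $\omega$ can be singular even when the boundary is smooth. Two theories have grown out of these examples, each with its own hypothesis on the coefficients.

\begin{itemize}
\item[(T)] If $A$ is $t$-independent, then $\omega\in A_\infty(\sigma)$ above every Lipschitz graph. This was proved by Jerison and Kenig \cite{JK1} for symmetric $A$, by Kenig, Koch, Pipher and Toro \cite{KKPT} for $n=1$, and by Hofmann, Kenig, Mayboroda and Pipher \cite{HKMP} in general. Ulmer \cite{U} has allowed $\int\|\pd_tA(t,\cdot)\|_\infty dt<\infty$ and, for $n=1$, an $L_1$ Carleson condition on $\pd_tA$.

\item[(C)] Kenig and Pipher \cite{KP} proved that $\omega\in A_\infty(\sigma)$ if the squared oscillation of $A$ on Whitney cubes satisfies a Carleson condition, now called the Dahlberg--Kenig--Pipher (DKP) condition. See \cite{HMMTZ} for the theory on rough domains. By Fefferman, Kenig and Pipher \cite{FKP}, the $A_\infty$ property survives perturbations of $A$ which satisfy a similar condition.
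\end{itemize}

Our main result is that no hypothesis on the coefficients is needed when the boundary is in general position. The role of $t$-independence in (T) is only to make all positions equivalent. For $y\in\R^{1+n}$, let $\omega_y^\bx$ be the elliptic measure on $\Omega$ for the coefficients $A(\cdot+y)$. Up to translation, this is the elliptic measure for $A$ on $\Omega+y$.

\begin{thm}\label{thm:1}
Let $A$ be any real $\kappa$-elliptic coefficients on $\R^{1+n}$. Assume either that
\begin{itemize}
\item[{\rm (I)}] $\Omega$ is a bounded chord-arc domain and $Y=\R^{1+n}$, or that
\item[{\rm (II)}] $\Omega=\{t>\varphi(x)\}$ with $\varphi$ Lipschitz, and $Y=\R e$.
\end{itemize}
Then $\omega_y^\bx$ and $\sigma$ are mutually absolutely continuous for almost every $y\in Y$.

Moreover, there are $p>1$ and $C<\infty$, depending only on $n$, $\kappa$ and the chord-arc or Lipschitz constants, with the following property. If $\Delta$ is a surface ball of radius $r<\diam\Omega$ and $I\subset Y$ is a ball of radius $r$, then $k_y:=\sigma(\Delta)\,d\omega_y^{\bx_\Delta}/d\sigma$ satisfies
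\begin{equation}\label{eq:main}
  \fint_I\fint_\Delta\big(k_y^{\,p}+k_y^{\,1-p}\big)\,d\sigma\,dy\le C.
\end{equation}
\end{thm}

We list some consequences and limits of this theorem.

\begin{itemize}
\item If $A$ is $t$-independent, then in case (II) the kernel $k_y$ does not depend on $y$, and \eqref{eq:main} says that $\omega\in A_\infty(\sigma)$. We thus obtain a short proof of the main theorem of \cite{HKMP}.

\item On almost every translate of a bounded chord-arc domain, the Dirichlet problem can be solved for all data in $L_q(\sigma)$, $q$ large, with non-tangential convergence $\sigma$-almost everywhere. See Corollary~\ref{cor:dir}.

\item If $A$ is a measurable random field whose law is invariant under translations in $Y$, then Fubini's theorem gives mutual absolute continuity almost surely on the fixed domain $\Omega$. No mixing is needed.

\item The exceptional set of translations cannot be removed, by \cite{CFK} or Theorem~\ref{thm:3}(iii) below. The exponent $p$ must depend on $\kappa$, by the $t$-independent example in \cite[Thm. 3.2.1]{KKPT}. We do not assert that $\omega_y\in A_\infty(\sigma)$ for individual $y$.

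\item For $n\ge2$, case (II) has no analogue for the Neumann problem. Mourgoglou \cite{Mo} has recently shown that this problem can fail in every $L_p$ for $t$-independent coefficients.
\end{itemize}

The proof rests on a number which measures how far the equation is from having homogenized on a cube $U\subset\R^{1+n}$ of side $\ell(U)$. Let
$$
  \|f\|_U^2:=\fint_U|f|^2,\qquad
  \|F\|_{-1,U}:=\sup\Big\{\Big|\fint_UF\cdot\Psi\Big|\ ;\ \Psi\in\mathring W^1_2(U),\ \|\nabla\Psi\|_U\le1\Big\},
$$
and define
\begin{equation}\label{eq:alpha}
  \alpha_A(U):=\frac1{\ell(U)}\inf_{v,b}\Big(\|v-t\|_U+\|A^*\nabla v-b\|_{-1,U}\Big).
\end{equation}
The infimum is over all $b\in\R^{1+n}$ and all $v\in W^1_2(U)$ with $\divv A^*\nabla v=0$ in $U$.

The Whitney cubes of $\R^{1+n}_+$ are the cubes $W=(\ell(P),2\ell(P))\times P$, where $P\subset\R^n$ is dyadic. We write $W\prec Q$ if $P\subset Q$. Non-negative numbers $c_W$ form a \emph{Carleson sequence} if $\sum_{W\prec Q}c_W\ell(W)^n\lesssim|Q|$ for all dyadic $Q\subset\R^n$. On a fixed half space we have the following criterion.

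\begin{thm}\label{thm:2}
Let $A$ be real $\kappa$-elliptic coefficients on $\R^{1+n}_+$. If the numbers $\alpha_A(\frac32W)^2$ form a Carleson sequence, then $\omega\in A_\infty(\sigma)$.
\end{thm}

This criterion joins (T) to the DKP theory, and it determines which power of the transversal derivative has to be controlled.

\begin{thm}\label{thm:3}
Consider real $\kappa$-elliptic coefficients $A$ on $\R^{1+n}_+$, $n\ge1$.
\begin{itemize}
\item[{\rm (i)}] Let $C^1,\dots,C^N$ be bounded real $t$-independent matrices, and let $\mK\subset\R^N$ be a compact set such that $C_\theta:=\sum_j\theta_jC^j$ is $\kappa$-elliptic for all $\theta\in\mK$. If the numbers $\inf_{\theta\in\mK}\|A-C_\theta\|^2_{L_\infty(\frac32W)}$ form a Carleson sequence, then $\omega\in A_\infty(\sigma)$.
\item[{\rm (ii)}] If the numbers $\epsilon_W:=\ell(W)\|\pd_tA\|_{L_\infty(W)}$ form a Carleson sequence, then $\omega\in A_\infty(\sigma)$.
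\item[{\rm (iii)}] For some $\kappa>0$ there is a symmetric $A$ such that the numbers $\epsilon_W^q$ form a Carleson sequence for every $q>1$, but $\omega$ is singular with respect to $\sigma$.
\end{itemize}
\end{thm}

With constant $C^j$, part (i) is the theorem of \cite{KP} on the half space. With $\mK$ a single point, it is the theorem of \cite{HKMP} and its Carleson perturbations. It also covers the sum of an elliptic $t$-independent matrix and an elliptic DKP matrix, which neither theory does. To our knowledge, (ii) was known only for $n=1$ \cite{U}. Part (iii) with $q=2$ shows that the DKP condition cannot be imposed on the transversal derivative alone.

Our starting point is Ros\'en's paper \cite{R}. There the layer potentials of all $t$-independent systems are estimated through the quadratic estimates behind the solution \cite{AHLMT} of the Kato problem. In the same paper, fundamental solutions for coefficients depending on all variables are obtained by viewing them as $t$-independent in one more dimension. In that spirit, we apply the quadratic estimates in the full dimension $1+n$, and to an auxiliary system although our equation is scalar. They show that \emph{every} equation homogenizes at most scales and locations in $\R^{1+n}$. Fubini's theorem then transfers this to almost every boundary.

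We borrow several other ideas. Correcting the function $t$ by resolvents, in dimension $n$, goes back to \cite{HKMP}. Step (iv) in the proof of Proposition~\ref{prop:entropy} is the integration by parts of \cite{KP}, and the quotient of the Green function by $t$ was studied for DKP coefficients in \cite{DLM}. Quantities like \eqref{eq:alpha} are standard in quantitative homogenization \cite{AKMo}. The closest predecessor of Theorem~\ref{thm:2} that we know is the work of David, Gloria, Mayboroda and Qi \cite{DGMQ}, who obtain $A_\infty$ for coefficients which oscillate periodically and fast enough on each Whitney cube. The example in Theorem~\ref{thm:3}(iii) is a variant of the quasiconformal construction in \cite{CFK}.

Section~\ref{sec:quad} contains the estimate of $\alpha_A$ in the whole space. In Section~\ref{sec:half} we bound positive solutions from below in terms of $\alpha_A$. This is applied to elliptic measure in Section~\ref{sec:lip}, where Theorem~\ref{thm:2} is proved. Theorem~\ref{thm:1} is proved in Section~\ref{sec:transl}, and Theorem~\ref{thm:3} in Section~\ref{sec:tdep}. Implicit constants depend only on $n$, $\kappa$ and the constants in the hypotheses at hand.

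\section{Quadratic estimates and homogenization}\label{sec:quad}

We begin with elementary properties of the numbers \eqref{eq:alpha}. Note that $\|F\|_{-1,U}\lesssim\ell(U)\|F\|_U$, by Poincar\'e's inequality.

\begin{lem}\label{lem:basic}
Let $A$ and $A'$ be real and $\kappa$-elliptic. Then
\begin{itemize}
\item[{\rm (i)}] $\alpha_A(U)\lesssim1$,
\item[{\rm (ii)}] $\alpha_A(U)\lesssim\alpha_A(U')$ if $U\subset U'$ and $\ell(U')\le3\ell(U)$, and
\item[{\rm (iii)}] $\alpha_A(U)\lesssim\alpha_{A'}(2U)+\|A-A'\|_{L_\infty(U)}$.
\end{itemize}
\end{lem}

\begin{proof}
For (i), take $b=0$ and let $v$ be the solution with boundary values $t$. For (ii), restrict $v$ and extend test fields by zero.

For (iii), let $(v',b)$ be almost optimal for $A'$ on $2U$. By (i) and Caccioppoli's inequality, $\|\nabla v'\|_U\lesssim1$. Let $\psi\in\mathring W^1_2(U)$ solve $\divv A^*\nabla\psi=\divv(A-A')^*\nabla v'$. Then $v=v'-\psi$ solves $\divv A^*\nabla v=0$ in $U$, and
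$$
  \ell(U)^{-1}\|v-v'\|_U+\|A^*\nabla v-(A')^*\nabla v'\|_U\lesssim\|A-A'\|_{L_\infty(U)}.
$$
So $(v,b)$ gives the stated bound.
\end{proof}

We use the Kato square root estimate for systems, due to Auscher, Hofmann, McIntosh and Tchamitchian \cite{AHMT}, in the following form. See also \cite{AKM}. Let $\mathbf L=-\divv\mathbf A\nabla$ act on $\C^m$-valued functions on $\R^{1+n}$, where $\mathbf A$ is bounded and $\operatorname{Re}(\mathbf A\xi,\xi)\ge\kappa|\xi|^2$ pointwise. Then
\begin{equation}\label{eq:kato}
  \int_0^\infty\big\|r^{-1}\big((1+r^2\mathbf L)^{-1}\mathbf v-\mathbf v\big)\big\|_2^2\,\frac{dr}r\lesssim\|\nabla\mathbf v\|_2^2,\qquad\mathbf v\in W^1_2,
\end{equation}
with a constant depending only on $n$, $m$, $\kappa$ and $\|\mathbf A\|_\infty$.

\begin{prop}\label{prop:carleson}
For all real $\kappa$-elliptic $A$ on $\R^{1+n}$ and all dyadic cubes $R\subset\R^{1+n}$, we have
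\begin{equation}\label{eq:carleson}
  \sum_{U\subset R}\alpha_A(3U)^2|U|\lesssim|R|,
\end{equation}
where the sum is over dyadic cubes. The estimate remains true if $\alpha_A(3U)$ is replaced by its supremum over either of the following families of real $\kappa$-elliptic coefficients, with a constant depending on $M$, respectively on $\mK$ and $\|C^j\|_\infty$:
\begin{itemize}
\item[{\rm (a)}] a curve $(C_s)_{0\le s\le M}$ with $\|C_s-C_{s'}\|_\infty\le|s-s'|$;
\item[{\rm (b)}] a family $(\sum_j\theta_jC^j)_{\theta\in\mK}$, with $C^j$ bounded and $\mK\subset\R^N$ compact.
\end{itemize}
\end{prop}

\begin{proof}
(i) Let $t_R$ be the height of the centre of $R$. Fix a compactly supported Lipschitz function $v$ with $v=t-t_R$ on $3R$ and $\|\nabla v\|_2^2\lesssim|R|$. For a bounded and pointwise accretive complex matrix $B$, put
$$
  v_r:=(1-r^2\divv B\nabla)^{-1}v,\qquad F_r:=B\nabla v_r,\qquad\bar F_r:=(1-r^2\Delta)^{-1}F_r,
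$$
and $\gamma^B_r:=\big(r^{-1}(v_r-v),\,r\nabla\bar F_r\big)$. We claim that
\begin{equation}\label{eq:gamma}
  \int_0^\infty\|\gamma_r^B\|_2^2\,\frac{dr}r\lesssim|R|.
\end{equation}
Fix indices $i,j$ and consider the triangular system
$$
  \mathbf L(w_0,w_1):=\big(-\divv B\nabla w_0,\ -\Delta w_1-\epsilon\,\pd_i(B\nabla w_0)_j\big).
$$
Its coefficients are pointwise accretive if $\epsilon>0$ is small, depending on the bounds for $B$. Solving first for $w_0$ and then for $w_1$ gives
$$
  (1+r^2\mathbf L)^{-1}(v,0)=\big(v_r,\ \epsilon r^2\pd_i(\bar F_r)_j\big).
$$
Hence \eqref{eq:gamma} follows from \eqref{eq:kato}, on summing over $i,j$.

(ii) Let $B=A^*$, $U\subset R$ and $\ell(U)<r<2\ell(U)$. Let $\psi\in\mathring W^1_2(3U)$ solve
$$
  \divv B\nabla\psi=\divv F_r=r^{-2}(v_r-v).
$$
Then $r^{-1}\|\psi\|_{3U}+\|\nabla\psi\|_{3U}\lesssim\|\gamma_r^B\|_{3U}$. The function $\tilde v:=v_r-\psi+t_R$ solves $\divv B\nabla\tilde v=0$ in $3U$, and $\|\tilde v-t\|_{3U}\lesssim r\|\gamma_r^B\|_{3U}$. If $b$ is the mean of $\bar F_r$ over $3U$, then
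$$
  B\nabla\tilde v-b=-B\nabla\psi+(\bar F_r-b)-r^2\Delta\bar F_r.
$$
Each of the three terms has norm $\|\cdot\|_{-1,3U}\lesssim r\|\gamma_r^B\|_{3U}$. For the second term we use Poincar\'e's inequality, and for the third we integrate by parts. Averaging in $r$, we obtain
\begin{equation}\label{eq:major}
  \alpha_A(3U)^2|U|\lesssim\|1_U\gamma^{A^*}\|_{\mathcal H}^2.
\end{equation}
Here $\mathcal H:=L_2(d\bx\,dr/r)$, and $1_U$ is the indicator of $3U\times(\ell(U),2\ell(U))$. These sets have bounded overlap, so \eqref{eq:carleson} follows.

(iii) For fixed $r$, the map $B\mapsto\gamma_r^B\in L_2$ is holomorphic on the open set of accretive $B\in L_\infty$. Since \eqref{eq:gamma} is locally uniform in $B$, so is the map $B\mapsto\gamma^B\in\mathcal H$. By Cauchy's estimates it is Lipschitz, with constant $\lesssim|R|^{1/2}$, on the convex set of real $\kappa$-elliptic matrices.

In case (a), $\gamma(s):=\gamma^{C_s^*}$ is therefore a Lipschitz curve in the Hilbert space $\mathcal H$, and
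$$
  \sup_s\|1_U\gamma(s)\|_{\mathcal H}^2\le2\|1_U\gamma(0)\|_{\mathcal H}^2+2M\int_0^M\|1_U\gamma'(s)\|_{\mathcal H}^2\,ds.
$$
In case (b), let $\gamma(\theta)$ correspond to $B=\sum_j\theta_j(C^j)^*$. The function $\|1_U\gamma(\theta)\|_{\mathcal H}^2$ is subharmonic on a bounded neighbourhood of $\mK$ in $\C^N$ on which \eqref{eq:gamma} is uniform. Its supremum over $\mK$ is thus bounded by a constant times its integral over this neighbourhood. In both cases we sum over $U$ and use \eqref{eq:major}.
\end{proof}

\section{Positive solutions on the half space}\label{sec:half}

For a dyadic cube $Q\subset\R^n$, write
$$
  \Lambda_A(Q):=\frac1{|Q|}\sum_{W\prec Q}\alpha_A(\tfrac32W)^2\ell(W)^n.
$$
The next result says that, in logarithmic mean, a positive solution cannot decay faster than $t$ unless $\Lambda_A(Q)$ is large. It matters later that the bound is linear in $\Lambda_A(Q)$, and that no supremum over subcubes appears.

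\begin{prop}\label{prop:entropy}
Let $\ell=\ell(Q)$, and let $G>0$ solve $\divv A^*\nabla G=0$ in $(0,5\ell)\times6Q$. Then for $\delta=2^{-m}\ell$, $m\ge0$, we have
$$
  \fint_Q\log\frac{G(\delta,x)}\delta\,dx\ge\fint_Q\log\frac{G(2\ell,x)}{2\ell}\,dx-C\big(1+\Lambda_A(Q)\big).
$$
\end{prop}

\begin{proof}
By scaling we may assume that $\ell=1$. Write $B=A^*$, $\Lambda=\Lambda_A(Q)$, $\ell_W=\ell(W)$ and $W^*=\frac98W$. Two Whitney cubes are \emph{neighbours}, $W\sim W'$, if $W^*$ meets $(W')^*$. In that case they touch, and their sides differ by at most a factor $2$. Fix a partition of unity $0\le\chi_W\in C_0^\infty(W^*)$ on $\R^{1+n}_+$ with $|\nabla^j\chi_W|\lesssim\ell_W^{-j}$ for $j\le2$.

Let $\mF$ consist of the cubes $W\prec Q$ with $\ell_W\ge\delta$. They tile $(\delta,2)\times Q$. Let $\mF'\supset\mF$ be the set of their neighbours. An \emph{edge cube} is a cube in $\mF'$ which has a neighbour, possibly itself, outside $\mF$. Such cubes lie along the top, the bottom or the sides of $(\delta,2)\times Q$, so
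\begin{equation}\label{eq:edge}
  \sum_{W\text{ edge}}\ell_W^n\lesssim1.
\end{equation}

(i) We attach to each Whitney cube a number $0<a_W\le1$, a function $v_W$ and a vector $b_W$ with the following properties. Here $F_W:=B\nabla v_W$ and $W'\sim W$.
\begin{gather}
  |v_W-t|\le t/2\ \text{ on }W^*,\qquad\|v_W-t\|_{W^*}\lesssim a_W\ell_W,\qquad\|\nabla v_W\|_{W^*}\lesssim1,\label{eq:p1}\\
  |b_W|\lesssim1,\qquad b_W\cdot e\ge\kappa/2,\qquad|b_W-b_{W'}|\lesssim a_W+a_{W'},\label{eq:p2}\\
  \Big|\int\theta\,(F_W-b_W)\cdot\nabla f\Big|\lesssim a_W|W|\,\|\nabla f\|_{W^*}.\label{eq:p3}
\end{gather}
The last estimate is to hold for all $f\in W^1_2(W^*)$ and all $\theta\in C_0^\infty(W^*)$ with $|\nabla^j\theta|\lesssim\ell_W^{-j}$, $j\le2$.

Call $W$ \emph{good} if $W\in\mF$ and $\alpha_A(\frac32W)<\alpha_0$, where $\alpha_0$ is a small constant chosen below. For all other cubes, take $a_W=1$, $v_W=t$ and $b_W=e$. Then \eqref{eq:p1}, \eqref{eq:p3} and the first two parts of \eqref{eq:p2} are trivial.

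For the finitely many good cubes, choose $\alpha_A(\frac32W)<a_W<\alpha_0$ so that $\sum a_W^2\ell_W^n\le1+\Lambda$. Let $(v_W,b_W)$ be a pair for which the expression in \eqref{eq:alpha}, on $\frac32W$, is less than $a_W$. Caccioppoli's inequality gives $\|\nabla v_W\|_{\frac54W}\lesssim1$. By the De Giorgi--Nash theorem, $v_W$ is H\"older continuous on $\frac54W$ with uniform scale invariant bounds. So if $|v_W-t|>t/2$ at a point of $W^*$, then $a_W\gtrsim1$. This is excluded when $\alpha_0$ is small, and \eqref{eq:p1} follows.

Let $\eta\ge0$ be a standard bump function of integral $1$, adapted to a cube in $\frac32W$ of side $\approx\ell_W$. By the definition of $\|\cdot\|_{-1}$,
\begin{equation}\label{eq:bmean}
  b_W=\int\eta F_W+O(a_W).
\end{equation}
Taking $\eta$ supported in $W$, we see that $|b_W|\lesssim1$. Testing $\divv F_W=0$ against $\eta(v_W-t)$ gives
$$
  \int\eta F_W\cdot e=\int\eta F_W\cdot\nabla v_W+\int(v_W-t)F_W\cdot\nabla\eta\ge\kappa\Big(\int\eta\,\pd_tv_W\Big)^2-Ca_W.
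$$
Since $\int\eta\,\pd_tv_W=1+O(a_W)$, we get $b_W\cdot e\ge\kappa/2$ when $\alpha_0$ is small. This fixes $\alpha_0$.

If $W\sim W'$ are both good, then $v_W-v_{W'}$ is a solution on $\frac32W\cap\frac32W'$, and this set contains a cube $2U$ of comparable size. By Caccioppoli's inequality, $\|F_W-F_{W'}\|_U\lesssim a_W+a_{W'}$. Now \eqref{eq:bmean}, with $\eta$ supported in $U$, gives the last part of \eqref{eq:p2}. If one of the two cubes is not good, that part is trivial.

Finally, for good $W$ the field $F_W-b_W$ is divergence free. With $\bar f$ the mean of $f$ over $W^*$, we thus have
$$
  \int\theta\,(F_W-b_W)\cdot\nabla f=-\int(F_W-b_W)\cdot\Psi,\qquad\Psi:=(f-\bar f)\nabla\theta.
$$
Poincar\'e's inequality gives $\|\nabla\Psi\|_{W^*}\lesssim\ell_W^{-1}\|\nabla f\|_{W^*}$, and \eqref{eq:p3} follows.

(ii) We glue these objects together. Define
$$
  \tau:=\sum_W\chi_Wv_W,\qquad b:=\sum_W\chi_Wb_W,\qquad\chi:=\sum_{W\in\mF}\chi_W,\qquad\psi:=\frac\chi{b_\no},
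$$
and $\beta_W:=\sum_{W'\sim W}a_{W'}$. Then $t/2\le\tau\le3t/2$, $\|\nabla\tau\|_{W^*}\lesssim1$ and $b_\no\approx1$. For $W\in\mF'$, either $\chi=1$ on $W^*$, or $W$ is an edge cube and $\beta_W\ge1$. Together with \eqref{eq:p2}, this gives
\begin{equation}\label{eq:slow}
  |\nabla b|+|\nabla\chi|+|\nabla\psi|\lesssim\beta_W/\ell_W\quad\text{on }W^*,\qquad W\in\mF'.
\end{equation}
Also $|\nabla^j\psi|\lesssim t^{-j}$ for $j\le2$. A cube in $\mF$ which is not good has $a_W\le\alpha_A(\frac32W)/\alpha_0$. Hence, by \eqref{eq:edge},
$$
  S:=\sum_{W\in\mF'}\beta_W^2\ell_W^n\lesssim1+\Lambda.
$$
Since $\sum\nabla\chi_W=0$, we have
$$
  B\nabla\tau-b=\sum_W\chi_W(F_W-b_W)+\sum_W(v_W-t)B\nabla\chi_W.
$$
Therefore \eqref{eq:p1} and \eqref{eq:p3} yield
\begin{equation}\label{eq:replace}
  \Big|\int\theta\,(B\nabla\tau-b)\cdot\nabla f\Big|\lesssim\sum_{W\in\mF'}\beta_W\ell_W^{n+1}\|\nabla f\|_{W^*},
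\end{equation}
whenever $\theta$ is smooth, $|\nabla^j\theta|\lesssim t^{-j}$ for $j\le2$, and $\theta\nabla f$ is supported in $\supp\chi$.

(iii) Put
$$
  w:=\log(G/\tau),\qquad g_W:=\ell_W\|\nabla w\|_{W^*},\qquad J:=\sum_{W\in\mF'}g_W^2\ell_W^n.
$$
For $W\in\mF'$, the function $G$ is a positive solution on $\frac32W$. The logarithmic Caccioppoli inequality gives $\|\nabla\log G\|_{W^*}\lesssim1/\ell_W$, and so $g_W\lesssim1$.

Test the equation for $G$ against $\psi\tau/G$. Since $(\tau/G)\nabla G=\nabla\tau+\tau\nabla w$ and $\nabla(\psi\tau/G)=(\tau/G)(\nabla\psi-\psi\nabla w)$, we obtain
$$
  \int\psi\tau\,B\nabla w\cdot\nabla w=\int\tau B\nabla w\cdot\nabla\psi+\int B\nabla\tau\cdot\nabla\psi-\int\psi\,B\nabla\tau\cdot\nabla w.
$$
The left hand side is at least $cJ-C$, by \eqref{eq:edge} and $g_W\lesssim1$. The first term on the right is $O(\sqrt{SJ})$, by \eqref{eq:slow}. In the other two terms we may replace $B\nabla\tau$ by $b$, at a cost of $O(S+\sqrt{SJ})$. This is \eqref{eq:replace} with $(\theta,f)=(1,\psi)$ and with $(\theta,f)=(\psi,w)$.

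Now let $V:=b/b_\no$ and $f:=w+\log b_\no$. Then
$$
  b\cdot\nabla\psi-\psi\,b\cdot\nabla w=V\cdot\nabla\chi-\chi V\cdot\nabla f,
$$
and $\int|\nabla\chi|\lesssim1$ by \eqref{eq:edge}. We conclude that
\begin{equation}\label{eq:J}
  cJ+\int\chi V\cdot\nabla f\le C\big(1+S+\sqrt{SJ}\big).
\end{equation}

(iv) We have $V_\no=1$ and $\ell_W\|\nabla f\|_{W^*}\lesssim g_W+\beta_W$. The horizontal field $Z:=\chi V_\ta$ is smooth and compactly supported, and $|\nabla Z|\lesssim\beta_W/\ell_W$ on $W^*$. Inserting $1=\pd_tt$ and integrating by parts, first for smooth $f$, gives
$$
  \int Z\cdot\nabla_\ta f=\int t\,\big(\divv_\ta Z\,\pd_tf-\pd_tZ\cdot\nabla_\ta f\big)=O\big(S+\sqrt{SJ}\big).
$$
We insert this in \eqref{eq:J} and absorb $\sqrt{SJ}$, to get $\int\chi\,\pd_tf\le C(1+\Lambda)$.

The function $\chi$ differs from the indicator of $(\delta,2)\times Q$ only on edge cubes. The integral of $|\nabla f|$ over these is $O(1)$, by \eqref{eq:edge}. Hence
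$$
  \int_Q\big(f(2,x)-f(\delta,x)\big)\,dx\le C(1+\Lambda).
$$
Since $f=\log(G/t)+O(1)$, this is the stated estimate.
\end{proof}

\section{Elliptic measure on Lipschitz graph domains}\label{sec:lip}

We use the following standard facts for real $\kappa$-elliptic coefficients on an NTA domain. See \cite{CFMS,JK2}, and \cite{KKPT,DFM} for non-symmetric coefficients. Let $\Delta=\Delta(\xi,r)$, and let $C$ be large.

\begin{itemize}
\item[(E1)] If $u\ge0$ is a solution in $\Omega\cap B(\xi,Cr)$ which vanishes continuously on $\Delta(\xi,Cr)$, then $u\lesssim(\dist(\cdot,\pd\Omega)/r)^\beta u(\bx_\Delta)$ in $\Omega\cap B(\xi,r)$, for some $\beta>0$.
\item[(E2)] For two such positive solutions, $u/u'\approx u(\bx_\Delta)/u'(\bx_\Delta)$ in $\Omega\cap B(\xi,r)$.
\item[(E3)] We have $\omega^{\bx_\Delta}(\Delta)\approx1$. If $\bx\notin B(\xi,Cr)$ and $E\subset\Delta$, then
$$
  \omega^\bx(\Delta(\xi,2r))\approx\omega^\bx(\Delta)\approx r^{n-1}G(\bx,\bx_\Delta),\qquad\omega^\bx(E)\approx\omega^\bx(\Delta)\,\omega^{\bx_\Delta}(E).
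$$
Here the Green function $G(\bx,\cdot)$ solves the equation with coefficients $A^*$ away from $\bx$.
\end{itemize}

Given a cube $Q\subset\R^n$ with side $\ell$ and centre $x_Q$, and a Lipschitz function $\varphi$ on $\R^n$, define the box and the pole
$$
  T_\varphi:=\{(\varphi(x)+t,x)\ ;\ 0<t<8\ell,\ x\in8Q\},\qquad\bx_T:=(\varphi(x_Q)+6\ell,\,x_Q).
$$
We identify subsets of $Q$ with the corresponding subsets of the graph of $\varphi$. Below we use the convention $0\cdot\infty=0$.

\begin{prop}\label{prop:box}
Let $Q$ be dyadic, and let $\omega_T$ be the elliptic measure for $A$ on $T_0$, with pole $\bx_T$. Then for all Borel sets $E\subset Q$,
$$
  \frac{|E|}{|Q|}\log\frac1{\omega_T(E)}\lesssim1+\Lambda_A(Q).
$$
\end{prop}

\begin{proof}
Let $G=G(\bx_T,\cdot)$ be the Green function of $T_0$, and let
$$
  k_\delta(x):=|Q|\,\frac{\omega_T(\Delta(x,\delta))}{|\Delta(x,\delta)|}.
$$
For $x\in Q$ and small $\delta$, (E3) and Harnack's inequality give $G(\delta,x)/\delta\approx k_\delta(x)/|Q|$ and $G(2\ell,x)/\ell\approx1/|Q|$. So Proposition~\ref{prop:entropy} shows that $\fint_Q\log k_\delta\ge-C(1+\Lambda_A(Q))$. Since $\fint_Q\log^+k_\delta\le\fint_Qk_\delta\le1$, it follows that
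$$
  \fint_Q\log^+(1/k_\delta)\lesssim1+\Lambda_A(Q).
$$
As $\delta\to0$, $k_\delta$ converges almost everywhere to $k$, where $k/|Q|$ is the density of the absolutely continuous part of $\omega_T$. By Fatou's lemma, $k$ obeys the same bound. If $|E|>0$, Jensen's inequality now gives
$$
  \omega_T(E)\ge\frac{|E|}{|Q|}\fint_Ek\ge\frac{|E|}{|Q|}\exp\Big(-C\frac{|Q|}{|E|}\big(1+\Lambda_A(Q)\big)\Big).
$$
Take logarithms, and use that $s\log(1/s)\le1$.
\end{proof}

We now remove $\Lambda_A(Q)$ by averaging over vertical translations.

\begin{prop}\label{prop:avbox}
Let $A$ be any real $\kappa$-elliptic coefficients on $\R^{1+n}$. Let $\omega_{T,h}$ be the elliptic measure for $A(\cdot+he)$ on $T_\varphi$, with pole $\bx_T$. Then there is a measurable function $\lambda$ on $\R$ such that
$$
  \frac{|E|}{|Q|}\log\frac1{\omega_{T,h}(E)}\le\lambda(h)\qquad\text{and}\qquad\fint_J\lambda(h)\,dh\le C,
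$$
for all $h\in\R$, all Borel sets $E\subset Q$ and all intervals $J$ of length $\ell(Q)$. The constant $C$ depends only on $n$, $\kappa$ and $\|\nabla\varphi\|_\infty$.
\end{prop}

\begin{proof}
The map $(t,x)\mapsto(t+\varphi(x),x)$ is bi-Lipschitz on $\R^{1+n}$ and commutes with vertical translations. It pulls $A$ back to real elliptic coefficients. We may therefore assume that $\varphi=0$ and, after translating and scaling, that $Q$ is a dyadic unit cube.

Let $W\prec Q$, and let $U$ be the dyadic cube in $\R^{1+n}$ of side $\ell(W)$ which contains the centre of $W+he$. Then $\frac32W+he\subset3U$. Let $\mathcal U_h$ be the set of cubes $U$ obtained in this way. By Lemma~\ref{lem:basic}(ii),
$$
  \Lambda_{A(\cdot+he)}(Q)\lesssim\lambda_0(h):=\sum_{U\in\mathcal U_h}\alpha_A(3U)^2\ell(U)^n.
$$
A given $U$ belongs to $\mathcal U_h$ only for $h$ in an interval of length $\ell(U)$. Moreover, the cubes which occur for $h\in J$ lie in a bounded number of dyadic unit cubes $R$. Hence Proposition~\ref{prop:carleson} gives
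$$
  \int_J\lambda_0(h)\,dh\le\sum_R\sum_{U\subset R}\alpha_A(3U)^2|U|\lesssim1.
$$
By Proposition~\ref{prop:box}, we can take $\lambda=C(1+\lambda_0)$.
\end{proof}

The next lemma is the classical argument of Coifman and Fefferman \cite{CF}. We include the proof because we do not know absolute continuity in advance. Let $R_0$ be a set with a nested sequence of finite partitions into ``cubes'', starting with $\{R_0\}$, which generate its Borel sets. Call a finite non-zero measure on $R_0$ \emph{doubling} if the measure of each cube is at most $C_0$ times that of each of its children.

\begin{lem}\label{lem:CF}
Let $\mu$ and $\nu$ be doubling, with $\mu(R_0)=\nu(R_0)$. Assume that there is $0<\theta<1$ such that
\begin{equation}\label{eq:CF}
  \nu(E)\ge(1-\theta)\nu(R)\quad\Longrightarrow\quad\mu(E)\ge\theta\mu(R)
\end{equation}
for all cubes $R$ and Borel sets $E\subset R$. Then $d\mu=k\,d\nu$ and $\fint_{R_0}(k^p+k^{1-p})\,d\nu\le C$, where $p>1$ and $C$ depend only on $\theta$ and $C_0$.
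\end{lem}

\begin{proof}
Let $M=C_0/\theta$ and $O_0=R_0$. For $j\ge1$, let $O_j$ be the union of the maximal cubes with $\mu(R)>M^j\nu(R)$. A maximal cube $R$ of $O_j$ has $\mu(R)\le C_0M^j\nu(R)$, so
$$
  \nu(R\cap O_{j+1})\le M^{-j-1}\mu(R)\le\theta\nu(R).
$$
By \eqref{eq:CF}, $\mu(O_{j+1})\le(1-\theta)\mu(O_j)$. Let $k_i$ equal $\mu(R)/\nu(R)$ on each cube $R$ of generation $i$. Then $k_i\le M^{j+1}$ outside $O_{j+1}$, and so
$$
  \int k_i^p\,d\nu=\int k_i^{p-1}d\mu\le\sum_{j\ge0}M^{(j+1)(p-1)}(1-\theta)^j\mu(R_0)\le C\nu(R_0)
$$
if $p>1$ is close enough to $1$. Thus the martingale $k_i$ converges in $L_p(\nu)$ to a density $k$ of $\mu$.

Passing to complements shows that \eqref{eq:CF} also holds with $\mu$ and $\nu$ interchanged, and with $\theta/2$ in place of $\theta$. The same argument then gives $\nu\ll\mu$ and bounds $\int k^{-p}d\mu=\int k^{1-p}d\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
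By hypothesis, $\Lambda_A(Q)\lesssim1$ for all dyadic $Q$. Let $E\subset Q$ with $|E|\ge|Q|/2$. The maximum principle and Proposition~\ref{prop:box} give $\omega^{\bx_T}(E)\ge\omega_T(E)\gtrsim1$. If $\bx_0$ is a corkscrew point for a dyadic cube $Q_0\supset Q$, then (E3) and Harnack's inequality show that $\omega^{\bx_0}(E)\gtrsim\omega^{\bx_0}(Q)$. Hence Lemma~\ref{lem:CF} applies, after normalization, to $\omega^{\bx_0}$ and Lebesgue measure on $Q_0$. This is the reverse H\"older inequality, uniformly in $Q_0$.
\end{proof}

\section{Elliptic measure on translated domains}\label{sec:transl}

In this section we prove Theorem~\ref{thm:1}. Fix a surface ball $\Delta_0=\Delta(\xi_0,r)$, and write $\bx_0=\bx_{\Delta_0}$ and $\omega_y=\omega_y^{\bx_0}$. We first show that moving the domain by a distance $s$ changes elliptic measure at scale $s$ only by a bounded factor, however small $s/r$ is.

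\begin{lem}\label{lem:stable}
If $\xi\in\Delta(\xi_0,2r)$ and $|y-y'|\le s\le r$, then $\omega_y(\Delta(\xi,s))\approx\omega_{y'}(\Delta(\xi,s))$.
\end{lem}

\begin{proof}
By symmetry it suffices to prove $\lesssim$, and we may assume that $y'=0$. Let $G_1$ and $G_2$ be the Green functions for $A$ on $\Omega+y$ and on $\Omega$, with poles $\bx_0+y$ and $\bx_0$, extended by zero. Let $B_j:=B(\xi,2^js)$, and let $\bz_j$ be a corkscrew point for $\Delta(\xi,2^js)$. Let $J$ be the largest integer with $2^Js\le cr$, where $c$ is so small that both poles are far from $B_J$.

Let $j_0$ be a large constant. If $J<j_0$, then both measures are $\approx1$ by (E3) and Harnack's inequality. So assume that $J\ge j_0$. For $j\ge j_0$, the point $\bz_j$ is a corkscrew point at scale $2^js$ also for $\Omega+y$. Put
$$
  m_j:=G_1(\bz_j)/G_2(\bz_j),\qquad j_0\le j\le J.
$$
By (E3), $m_J\approx1$.

Let $\omega_D$ be the elliptic measure for $A^*$ on $D:=\Omega\cap B_J$. Since $G_1$ is a continuous subsolution near $\overline D$,
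$$
  G_1(\bz_j)\le\int_{\pd D}G_1\,d\omega_D^{\bz_j}.
$$
Every point of $\pd\Omega$ is within distance $s$ of $\pd\Omega+y$. So (E1), on $\Omega+y$, gives
$$
  G_1\lesssim2^{-\beta i}G_1(\bz_i)\ \text{ on }\pd\Omega\cap B_i,\quad j_0\le i\le J,\qquad G_1\lesssim G_1(\bz_J)\ \text{ on }\pd B_J.
$$
The solution $\bz\mapsto\omega_D^\bz(\pd D\setminus B_{i})$ is bounded by $1$ and vanishes on $\pd\Omega\cap B_i$. By (E2), or by Harnack's inequality if $i-j$ is small,
$$
  \omega_D^{\bz_j}(\pd D\setminus B_i)\lesssim G_2(\bz_j)/G_2(\bz_i),\qquad j\le i\le J.
$$
Split $\pd D$ into its parts in $B_j$, in the annuli $B_i\setminus B_{i-1}$ with $j<i\le J$, and on $\pd B_J$. Using $G_2(\bz_{i-1})\approx G_2(\bz_i)$ and dividing by $G_2(\bz_j)$, we obtain
$$
  m_j\le Cm_J+C\sum_{i=j}^J2^{-\beta i}m_i,\qquad j_0\le j\le J,
$$
with $C$ independent of $j_0$. Choose $j_0$ so that $C\sum_{i\ge j_0}2^{-\beta i}\le1/2$. Then $\max_jm_j\le2Cm_J\lesssim1$. Finally, (E3) on the two domains gives
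$$
  \omega_y(\Delta(\xi,s))\approx s^{n-1}G_1(\bz_{j_0})\lesssim s^{n-1}G_2(\bz_{j_0})\approx\omega_0(\Delta(\xi,s)).
$$
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
(i) The multiplication operators $A(\cdot+y)$ on $L_2$ depend strongly continuously on $y$. Hence the energy solution with given compactly supported Lipschitz data depends continuously on $y$, in energy norm and, by the De Giorgi--Nash theorem, pointwise. So $y\mapsto\omega_y^\bx$ is weakly continuous, and we can define Borel measures on $\pd\Omega\times Y$ by
$$
  \mu(E):=\int_Y\omega_y(E_y)\,dy,\qquad\nu(E):=\int_Y\sigma(E_y)\,dy,
$$
where $E_y=\{\xi\ ;\ (\xi,y)\in E\}$.

Take a system of dyadic partitions of $\pd\Omega$, as in \cite{HK}. A cube $S$ of side $s$ in this system contains, and is contained in, a surface ball of radius $\approx s$. On $\pd\Omega\times Y$ we use the cubes $R=S\times I$, where $I\subset Y$ is a dyadic cube of the same side. Given a ball $I_0\subset Y$ of radius $r$, we cover $\Delta_0\times I_0$ by a bounded number of such cubes $R_0$, whose side is a small fixed multiple of $r$.

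By Lemma~\ref{lem:stable} and the doubling in (E3),
\begin{equation}\label{eq:const}
  \omega_y(S)\approx\mu(R)/|I|\qquad\text{for all }y\in I,\quad R=S\times I\subset R_0.
\end{equation}
In particular $\mu$, like $\nu$, is doubling on $R_0$. Moreover $\mu(R_0)\approx|I_0|$ and $\nu(R_0)\approx\sigma(\Delta_0)|I_0|$.

(ii) We verify \eqref{eq:CF} for $R=S\times I\subset R_0$ of side $s$. In suitable orthonormal coordinates with $e\in Y$, there is a box $T_\varphi\subset\Omega$ over a cube $Q$, such that
\begin{equation}\label{eq:DJ}
  \ell(Q)\approx s,\qquad\|\nabla\varphi\|_\infty\lesssim1,\qquad|\{x\in Q\ ;\ (\varphi(x),x)\in S\}|\ge\theta_0|Q|,
\end{equation}
with $\theta_0\approx1$. In case (II) this is clear. In case (I), David and Jerison \cite{DJ} provide a Lipschitz subdomain of $\Omega$, of size $\approx s$ and with uniform constants, whose boundary meets $S$ in a set of measure $\gtrsim s^n$. Cover the boundary of this subdomain by the bases of a bounded number of boxes. One of these satisfies \eqref{eq:DJ}.

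Let $E\subset R$ be a Borel set with $\nu(E)\ge(1-\theta)\nu(R)$, and put $E'_y:=\{x\in Q\ ;\ (\varphi(x),x)\in E_y\}$. By Chebyshev's inequality, $\sigma(S\setminus E_y)\le2\theta\sigma(S)$ for $y$ in a set $I'\subset I$ with $|I'|\ge|I|/2$. If $\theta$ is small, then \eqref{eq:DJ} gives $|E_y'|\ge\theta_0|Q|/2$ for $y\in I'$.

By the maximum principle, $\omega_y^{\bx_T}(E_y)$ is at least the elliptic measure of $E_y'$ on $T_\varphi$, for the same coefficients and pole. Apply Proposition~\ref{prop:avbox} on each line in $Y$ parallel to $e$, and use Fubini's theorem. This gives
$$
  \fint_I\frac{|E'_y|}{|Q|}\log\frac1{\omega_y^{\bx_T}(E_y)}\,dy\lesssim1.
$$
Therefore $\omega_y^{\bx_T}(E_y)\gtrsim1$ for $y$ in a subset of $I'$ of measure at least $|I|/4$. The point $\bx_T$ is at distance $\approx s$ from both $S$ and $\pd\Omega$. So for these $y$, (E3) and Harnack's inequality give $\omega_y(E_y)\gtrsim\omega_y(S)$. By \eqref{eq:const}, $\mu(E)\gtrsim\mu(R)$, with a constant independent of $\theta$. This is \eqref{eq:CF}, after decreasing $\theta$.

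(iii) Lemma~\ref{lem:CF} now shows that $\sigma(\Delta_0)\,d\mu=k\,d\nu$ on $R_0$, where $\fint_{R_0}(k^p+k^{1-p})\,d\nu\lesssim1$. Testing against the countably many boundary cubes, we find that $\sigma(\Delta_0)\,d\omega_y=k(\cdot,y)\,d\sigma$ on $\Delta_0$, for almost every $y\in I_0$. This proves \eqref{eq:main}, and in particular that $k>0$ almost everywhere.

Countably many sets $\Delta_0\times I_0$ cover $\pd\Omega\times Y$, and the null sets of $\omega_y^\bx$ do not depend on $\bx$. The mutual absolute continuity follows.
\end{proof}

\begin{cor}\label{cor:dir}
In case {\rm (I)} of Theorem~\ref{thm:1}, let $p'=p/(p-1)$ and $q_0=(p')^2$. Then the following holds for almost every $y$. If $q_0\le q<\infty$ and $f\in L_q(\sigma)$, then $u(\bx):=\int f\,d\omega_y^\bx$ solves $\divv A(\cdot+y)\nabla u=0$ and converges non-tangentially to $f$ at $\sigma$-almost every point. Its non-tangential maximal function satisfies
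$$
  \|N_*u\|_{L_{q/q_0}(\sigma)}\le C_{y,q}\|f\|_{L_q(\sigma)}.
$$
\end{cor}

\begin{proof}
For almost every $y$, the density $k=d\omega_y/d\sigma$ has $\int_{\pd\Omega}(k^p+k^{1-p})\,d\sigma<\infty$. With $s=q/p'>1$, H\"older's inequality gives continuous inclusions $L_q(\sigma)\subset L_s(\omega_y)\subset L_{q/q_0}(\sigma)$. For $f\in L_s(\omega_y)$ it is classical, see \cite{JK2,KKPT}, that $u\to f$ non-tangentially $\omega_y$-almost everywhere, and that $N_*u$ is dominated by the Hardy--Littlewood maximal function of $f$ with respect to $\omega_y$. That maximal operator is bounded on $L_s(\omega_y)$.
\end{proof}

\section{$t$-dependent coefficients on a fixed half space}\label{sec:tdep}

It remains to prove Theorem~\ref{thm:3}. Let $\mathcal C$ be a family of $t$-independent coefficients, of type (a) or (b) in Proposition~\ref{prop:carleson}. For $C\in\mathcal C$, the number $\alpha_C(U)$ is invariant under vertical translation of $U$. Each $W\prec Q$ has $\ell(Q)/\ell(W)$ dyadic vertical translates in $R=(0,\ell(Q))\times Q$. Hence Proposition~\ref{prop:carleson} gives
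\begin{equation}\label{eq:family}
  \sum_{W\prec Q}\sup_{C\in\mathcal C}\alpha_C(3W)^2\ell(W)^n\lesssim|Q|.
\end{equation}
Moreover, by Lemma~\ref{lem:basic}(iii),
\begin{equation}\label{eq:freeze}
  \alpha_A(\tfrac32W)\lesssim\sup_{C\in\mathcal C}\alpha_C(3W)+\inf_{C\in\mathcal C}\|A-C\|_{L_\infty(\frac32W)}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
(i) Apply \eqref{eq:family} and \eqref{eq:freeze} with $\mathcal C=(C_\theta)_{\theta\in\mK}$, and use Theorem~\ref{thm:2}.

(ii) The idea is to reparametrize each curve $t\mapsto A(t,x)$ by a majorant of its arc length. Fix a dyadic cube $Q$, which by scaling we take to have side $1$. For a Whitney cube $W$ over $P$, choose $1_P\le\eta_W\le1_{3P}$ with $|\nabla\eta_W|\lesssim1/\ell(W)$. Define
$$
  m(t,x):=\sum_W\frac{\epsilon_W}{\ell(W)}1_{(\ell(W),2\ell(W)]}(t)\,\eta_W(x),\qquad\rho(t,x):=\int_t^4m(t',x)\,dt',
$$
for $0\le t\le4$. Then $|\pd_tA|\le m$, and the Carleson hypothesis gives $\epsilon_W\lesssim1$ and
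\begin{equation}\label{eq:rho}
  \int_Q\rho(0,x)\,dx\lesssim1.
\end{equation}
In the same way, $\rho(0,x)<\infty$ for almost all $x\in\R^n$. For such $x$, the function $A(\cdot,x)$ extends continuously to $t=0$, and $|A(t,x)-A(t',x)|\le|\rho(t,x)-\rho(t',x)|$. We may therefore define
$$
  C_s(x):=A(t,x)\ \text{ if }s=\rho(t,x),\qquad C_s(x):=A(0,x)\ \text{ if }s\ge\rho(0,x).
$$
These coefficients are $t$-independent and $\kappa$-elliptic, and $\|C_s-C_{s'}\|_\infty\le|s-s'|$.

Let $W\prec Q$ lie over $P$, and put $s_W:=\inf_W\rho$. On $\frac32W$, the difference $|A-C_{s_W}|$ is bounded by the oscillation of $\rho$ there. Hence
$$
  \|A-C_{s_W}\|_{L_\infty(\frac32W)}\lesssim\epsilon'_W:=\sum_{W'}\frac{\ell(W)}{\ell(W')}\epsilon_{W'}.
$$
The sum is over the Whitney cubes $W'$, over $P'$, such that $\ell(W)/2\le\ell(W')\le2$ and $3P'$ meets $\frac32P$. Summing geometric series, we see that $\epsilon_W'\lesssim1$ and $\sum_{W\prec Q}\epsilon'_W\ell(W)^n\lesssim1$. Now \eqref{eq:family} and \eqref{eq:freeze}, with $\mathcal C=(C_s)_{0\le s\le M}$, give
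$$
  \sum_{W\prec Q,\ s_W\le M}\alpha_A(\tfrac32W)^2\ell(W)^n\le C_M|Q|.
$$
If $s_W>M$, then $\rho(0,\cdot)>M$ on $P$. Fix $M$ so large that, by \eqref{eq:rho}, the maximal such cubes $P=Q_i$ satisfy $\sum_i|Q_i|\le|Q|/2$. Each $W\prec Q$ missing from the last sum has $W\prec Q_i$ for some $i$. Repeating the argument on each $Q_i$ and iterating, we get $\Lambda_A(Q)\le2C_M$. So Theorem~\ref{thm:2} applies.

(iii) It suffices to treat $n=1$. For $n\ge2$ we add the identity matrix in the remaining variables. The elliptic measure then projects onto the planar one, and so is singular too.

Fix a small $\epsilon>0$. We choose in turn disjoint intervals $I_1,I_1',I_2,I_2',\dots$ in $(0,1)$, each to the left of the previous one, where $I_j$ and $I_j'$ have $dt/t$ measure $2^j/\epsilon$. After $I_j$ we choose an integer $N_j\ge3N_{j-1}$, and then $I_j'$, so that
$$
  N_j\inf I_j\ge3^j,\qquad N_j\sup I_j'\le\epsilon2^{-j}.
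$$
Let $\theta_j:(0,\infty)\to[0,1]$ be smooth, equal to $1$ to the left of $I_j$ and to $0$ to the right, with $|t\theta_j'|+|t^2\theta_j''|\lesssim\epsilon2^{-j}$. Let $\eta_j$ be associated with $I_j'$ in the same way. Define $\Phi(t,x):=(t\lambda(t,x),f(t,x))$, where
$$
  \lambda:=\prod_j\big(1+\tfrac12\eta_j(t)\cos N_jx\big),\qquad f:=\int_0^x\prod_j\big(1+\tfrac12\theta_j(t)\cos N_jz\big)\,dz.
$$
We estimate the entries of
$$
  H:=\lambda^{-1}D\Phi=\begin{bmatrix}1+t\pd_t\lambda/\lambda&t\pd_x\lambda/\lambda\\ \pd_tf/\lambda&\pd_xf/\lambda\end{bmatrix}.
$$
For each $t$, we have $\theta_j(t)\ne\eta_j(t)$ for at most one $j$. Thus $1/3\le\pd_xf/\lambda\le3$. Next, $t\pd_t\lambda/\lambda$ is $O(\epsilon2^{-j})$ on $I_j'$ and vanishes outside these intervals. Also $|t\pd_x\lambda/\lambda|\le\sum_jtN_j1_{\{t<\sup I_j'\}}\le\epsilon$.

Finally, $\pd_tf$ vanishes outside the intervals $I_j$. On $I_j$ we have $\lambda=\Pi:=\prod_{i<j}(1+\frac12\cos N_ix)\ge2^{-j}$, and
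$$
  |\pd_tf|=\tfrac12|\theta_j'|\,\Big|\int_0^x\Pi(z)\cos N_jz\,dz\Big|\lesssim|\theta_j'|\,(3/2)^j/N_j,
$$
since $\Pi$ has degree at most $N_j/2$ and the sum of its Fourier coefficients, which are non-negative, is at most $(3/2)^j$. So $\pd_tf/\lambda=O(\epsilon2^{-j})$ on $I_j$.

For small $\epsilon$, it follows that $H$ is bounded and $\det H\ge1/6$. Differentiating the same expressions in $t$ gives
\begin{equation}\label{eq:dtH}
  |t\pd_tH|\lesssim\sum_j2^{-j}1_{I_j\cup I_j'}(t)+\sum_jtN_j1_{\{t<\sup I_j'\}}.
\end{equation}
Let $A:=(\det H)(H^*H)^{-1}$. This matrix is symmetric and uniformly elliptic, and $t\pd_tA$ also obeys \eqref{eq:dtH}. Therefore
$$
  \sum_{k}\sup_{\ell(W)=2^{-k}}\epsilon_W^q\lesssim1+\sum_j2^{j(1-q)}<\infty\qquad\text{for }q>1,
$$
and so the numbers $\epsilon_W^q$ form a Carleson sequence.

The map $\Phi$ is the identity for $t\ge1$. As $t\to0$, we have uniformly $t\lambda\to0$ and $f(t,\cdot)\to f_0$, where $f_0$ is the primitive of the Riesz product $\prod_j(1+\frac12\cos N_jx)$. Also $f(t,x)-x$ is bounded. So $\Phi$ is a proper local diffeomorphism of $\R^2_+$, and hence a diffeomorphism. It is quasiconformal, with boundary homeomorphism $f_0$.

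If $u$ is harmonic, then $u\circ\Phi$ solves the equation with coefficients $A$. Thus $\omega$ is the pullback of harmonic measure under $f_0$, and has the same null sets as the Riesz product. The latter is singular, by \cite[Ch. V.7]{Z}. This completes the proof.
\end{proof}

\end{document}
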